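# A fully faithful Colmez functor for $\mathrm{GL}_2(K)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K$ be any finite extension of $\mathbb Q_p$. We construct an exact functor from admissible mod $p$ representations of $\mathrm{GL}_2(K)$ with a given central character and Gelfand–Kirillov dimension at most $[K:\mathbb Q_p]$ to finite-dimensional étale $(\varphi,\Gamma)$-modules. It is fully faithful modulo its kernel, and its image is closed under subquotients. For the generic representations attached to Shimura curves, with $K$ unramified and multiplicity one, it is a descent of the functor $D_A$ of Breuil–Herzig–Hu–Morra–Schraen, and it kills no nonzero subquotient.

## 1. Introduction

Fix a prime $p$ and a finite field $\mathbb F$ of characteristic $p$. Colmez's functor ([Col10]) attaches an étale $(\varphi,\Gamma)$-module to a finite length admissible representation $\pi$ of $\mathrm{GL}_2(\mathbb Q_p)$ over $\mathbb F$, and it forgets almost nothing. If $\pi$ is supersingular, then its module $D$ is irreducible, and the dual $\pi^\vee$ is recovered on the mirabolic subgroup as $\varprojlim_\psi D^\natural$.

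Now let $K/\mathbb Q_p$ have degree $d>1$. The supersingular representations of $\mathrm{GL}_2(K)$ are then unclassified ([BP12]) and not finitely presented ([Sch15], [Wu21]). Those occurring in the cohomology of Shimura curves are nevertheless small. Under mild hypotheses the Hecke eigenspaces have Gelfand–Kirillov dimension $d$ ([BHHMS1], [Sor26], [Zha26]) and finite length ([BHHMS4], [DLLM26]).

Colmez's functor has been generalized in [SV11], [Bre15] and, for unramified $K$, in [BHHMS2]. The last functor, $D_A$, takes values in modules over a completed localization $A$ of $\mathbb F[[\mathcal O_K]]$. On generic Hecke eigenspaces of multiplicity one it is étale of rank $2^d$, by [BHHMS3] and [Wan24].

These functors lose information. If the local Galois representation is irreducible and $d\ge3$, then $\pi$ is irreducible, but the formulas of [BHHMS3] show that $D_A(\pi)$ is decomposable. The closest work to ours is [BHHKMSS]. There a supersingular constituent $\pi$ is recovered from the image of $\pi^\vee$ in $D_A(\pi)$. But that image is not finitely generated over $\mathbb F[[\mathcal O_K]]$, and $D_A(\pi)$ can contain several minimal $\psi$-stable submodules. So the image could not be singled out.

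We show that the missing information is finite-dimensional: it is a descent to a field which does not depend on $\pi$.

Let $K$ be arbitrary, let $R=\mathbb F_p[[\mathcal O_K]]$, and let the multiplicative monoid $\Gamma=\mathcal O_K\setminus\{0\}$ act on $R$. The element $p$ acts as the Frobenius $\varphi$. The ring $R$ has a natural valuation $v$ (see §2), which is the order of vanishing at the maximal ideal when $K$ is unramified. Let $\widehat{\mathcal E}$ be the completion of $\operatorname{Frac}R$. We define $\mathcal E\subseteq\widehat{\mathcal E}$ to be the set of $x$ with the following property:

> for every $\varepsilon>0$ and all large $n$, there are $a,q\in R$ with $v(q)\le\varepsilon n$ and $v(qx-a)\ge n$.

This is a field. It is an analogue of Gonchar's class of functions admitting rapid rational approximation ([Gon74]). Put $\mathcal E_{\mathbb F}=\mathbb F\otimes_{\mathbb F_p}\mathcal E$, and define $\widehat{\mathcal E}_{\mathbb F}$ similarly.

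An *étale $(\varphi,\Gamma)$-module* is a finite-dimensional $\mathcal E_{\mathbb F}$-vector space with a continuous semilinear action of $\Gamma$ such that the image of $\varphi$ spans it. For unramified $K$ this amounts to commuting actions of $\varphi$ and $\mathcal O_K^\times$.

Let $\mathcal H_\zeta$ be the abelian category of admissible smooth representations of $G=\mathrm{GL}_2(K)$ over $\mathbb F$ with central character $\zeta$ and Gelfand–Kirillov dimension at most $d$.

**Theorem 1.1** (§5). *There is an exact contravariant functor $D$ from $\mathcal H_\zeta$ to étale $(\varphi,\Gamma)$-modules with the following properties.*

1. *Every subobject of $D(\pi)$ equals $D(\pi/\pi_1)$ for some subrepresentation $\pi_1$.*
2. *The functor induced on the Serre quotient $\mathcal H_\zeta/\ker D$ is fully faithful. If $D$ kills no nonzero subrepresentation of $\pi$ and no nonzero quotient of $\pi'$, then*
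$$\operatorname{Hom}_G(\pi',\pi)\xrightarrow{\ \sim\ }\operatorname{Hom}(D(\pi),D(\pi')).$$
3. *If $\pi$ is irreducible and $D(\pi)\ne0$, then $D(\pi)$ is irreducible and determines $\pi$ among the irreducible objects of $\mathcal H_\zeta$.*
4. *If $D$ kills no nonzero subquotient of $\pi$ or $\pi'$, then $\operatorname{Ext}^1_{G,\zeta}(\pi',\pi)$ injects into $\operatorname{Ext}^1(D(\pi),D(\pi'))$.*

There is no condition on $p$, on the ramification of $K$, or on the Serre weights.

The theorem can be restated in Galois terms. Consider the automorphisms of an algebraic closure of $\mathcal E$ that act on the perfection of $\mathcal E$ through $K^\times$, and let $\mathcal G$ be this group modulo powers of Frobenius. By [Kat73, Prop. 4.1.1], $D(\pi)$ is equivalent to a finite-dimensional representation of $\mathcal G$ over $\mathbb F$. For $K=\mathbb Q_p$ we have $\mathcal E=\mathbb F_p((X))$ and $\mathcal G=\mathrm{Gal}(\overline{\mathbb Q}_p/\mathbb Q_p)$.

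We also recover Colmez's formula. Put $\widehat D(\pi)=\widehat{\mathcal E}\otimes_{\mathcal E}D(\pi)$. Each $\gamma\in\Gamma$ has a standard left inverse $\psi_\gamma$ on this space, and we write $\psi=\psi_p$.

**Theorem 1.2** (§5). *Let $\pi\in\mathcal H_\zeta$ be absolutely irreducible and supersingular, with $D(\pi)\neq0$. Consider the closed $\mathbb F[[\mathcal O_K]]$-submodules of $\widehat D(\pi)$ that are stable under all $\psi_\gamma$ and contain a nonzero element of $D(\pi)$. There is a smallest one, $D(\pi)^\natural$, and*
$$\pi^\vee\cong\varprojlim\nolimits_\psi D(\pi)^\natural$$
*as representations of the mirabolic subgroup.*

Finally we compare $D$ with $D_A$ (Theorem 6.1). Together with the rank computations of [Wan24], this gives the following.

**Theorem 1.3** (§6). *Let $K$ be unramified. Let $\pi$ be a Hecke eigenspace as in [BHHMS4, §1.1], with generic Galois representation and multiplicity one. Then $D(\pi)$ has rank $2^d$, and*
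$$\widehat D(\pi)\cong\widehat{\mathcal E}_{\mathbb F}\otimes_AD_A(\pi).$$
*The map $\pi_1\mapsto D(\pi/\pi_1)$ is a bijection from subrepresentations of $\pi$ to subobjects of $D(\pi)$. The functor $D$ is fully faithful on the subquotients of all such $\pi$ with a given central character.*

The locality question of [BHHKMSS] thus becomes the comparison of two $\mathcal E_{\mathbb F}$-forms of one explicit module of rank $2^d$. We do not settle that question. Nor do we determine the essential image of $D$, or classify its kernel in general. The kernel contains the finite-dimensional representations, and it contains no principal series (Remark 4.6).

The proof of Theorem 1.1 has three steps.

**Step 1.** We measure the invariants of $\pi$ under $\left(\begin{smallmatrix}1&\mathcal O_K\\0&1\end{smallmatrix}\right)$ by Faltings' normalized length. The dimension bound makes this length finite. The action of $\left(\begin{smallmatrix}p&0\\0&1\end{smallmatrix}\right)$ then forces the invariants to be approximately free over $\mathbb F_p[K/\mathcal O_K]$ (Theorem 3.6).

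**Step 2.** An approximate basis gives a map from $\pi^\vee$ to an étale $\varphi$-module over $\widehat{\mathcal E}$. It plays the role of the explicit projective systems of [BHHMS3] and [Wan24]. Improving the approximation shows that the image lies in an $\mathcal E$-form (Theorem 4.4).

**Step 3.** Any element of this form is very close to the image of $\pi^\vee$ after multiplication by an element of small valuation. A high power of $\psi$ makes that factor harmless, and compactness produces a subrepresentation (Proposition 5.1). This use of elements of small valuation is in the spirit of [HH91].

### Organization of the article

In §2 we study $\mathcal E$. Steps 1, 2 and 3 are carried out in §§3, 4 and 5. The comparison with $D_A$ is in §6.

### Notation

We normalize $\mathrm{val}$ on $K$ by $\mathrm{val}(p)=1$. We fix a uniformizer $\varpi$ and write $e$ for the ramification index.

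For $a\in K$ put $[a]=\left(\begin{smallmatrix}1&a\\0&1\end{smallmatrix}\right)$. Let $N=[K]$ and $N_k=[p^k\mathcal O_K]$, so that $R=\mathbb F_p[[N_0]]$. We embed $K^\times$ in $G$ by $\gamma\mapsto\operatorname{diag}(\gamma,1)$. We write $t$ for the image of $p$ and put $S=N\rtimes t^{\mathbb Z}$. Let $B$ be the upper Borel subgroup, $I_1$ the upper pro-$p$ Iwahori subgroup, and $K_m=1+p^m\mathrm M_2(\mathcal O_K)$.

In §§3–4, representations and dimensions are over $\mathbb F_p$. An $\mathbb F$-structure is carried along by functoriality. Duals have the contragredient action and the profinite topology. The valuation of a vector or matrix is the minimum of the valuations of its entries.

## 2. The field $\mathcal E$

In this section, we define $v$ and prove the estimate for $\psi$ that is used throughout (Lemma 2.2).

Choose a $\mathbb Z_p$-basis of the maximal unramified subring of $\mathcal O_K$, and multiply it by $1,\varpi,\dots,\varpi^{e-1}$. This gives a basis $u_1,\dots,u_d$ of $\mathcal O_K$. With $X_i=[u_i]-1$ we have $R=\mathbb F_p[[X_1,\dots,X_d]]$. Let $v$ be the monomial valuation with
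$$v(X_i)=p^{\mathrm{val}(u_i)}\in[1,p).$$

Expanding $a\in\mathcal O_K$ in this basis gives $v([a]-1)\ge p^{\mathrm{val}(a)}$. Hence $v(\gamma x)\ge p^{\mathrm{val}(\gamma)}v(x)$ for $\gamma\in\Gamma$ and $x\in R$. Equality holds, because it holds for powers of $p$ and $\gamma$ divides such a power. So $\Gamma$ acts on $\widehat{\mathcal E}$ and preserves $\mathcal E$. We write $x\mapsto x^*$ for the action of $-1$.

Sums over $\mathcal O_K/\gamma$ are taken over a set of representatives containing $0$. The elements $[b]$ for $b\in\mathcal O_K/p$ form a basis of $R$ over $R^p$, and so do the monomials with all exponents less than $p$. Comparing the two bases gives
$$0\le v\Big(\sum_{b\in\mathcal O_K/p}[b]x_b^p\Big)-p\min_bv(x_b)\le dp^2.\tag{2.1}$$
This inequality extends to $\widehat{\mathcal E}$, and $\widehat{\mathcal E}=\bigoplus_b[b]\widehat{\mathcal E}^p$.

More generally, $\widehat{\mathcal E}=\bigoplus_{b\in\mathcal O_K/\gamma}[b]\gamma(\widehat{\mathcal E})$ for $\gamma\in\Gamma$. Indeed, the sum is closed and contains $\operatorname{Frac}R$. To see that it is direct, apply $\gamma'$ with $\gamma\gamma'=p^n$.

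**Lemma 2.1.** *The set $\mathcal E$ is a field containing $R$, and $\mathcal E=\bigoplus_{b\in\mathcal O_K/p}[b]\mathcal E^p$.*

*Proof.* The definition of $\mathcal E$ is unchanged if we ask for $v(qx-a)\ge cn$ with a fixed $c>0$. Finitely many elements of $\mathcal E$ can be approximated with a common $q$, by taking a product. Thus $\mathcal E$ is an $R$-module containing $R$. It is a ring because
$$q^2xx'-aa'=(qx-a)qx'+a(qx'-a').$$
If $x\ne0$, $\varepsilon<1$ and $n$ is large, then $v(a)=v(q)+v(x)$ and $v(ax^{-1}-q)\ge n-v(x)$. So $x^{-1}\in\mathcal E$.

Finally, write $x=\sum[b]x_b^p$ and $q^{p-1}a=\sum[b]a_b^p$ with $a_b\in R$. Applying (2.1) to $q^px-q^{p-1}a$ gives $v(qx_b-a_b)\ge n/p-dp$. Hence $x_b\in\mathcal E$. ∎

Let $D$ be an étale $\varphi$-module over $\mathcal E$ or $\widehat{\mathcal E}$. Each $z\in D$ is uniquely $\sum_{b\in\mathcal O_K/p}[b]\varphi(z_b)$, and we put $\psi(z)=z_0$. Then $z_b=\psi([-b]z)$ and $\psi(x^pz)=x\psi(z)$. On an étale $(\varphi,\Gamma)$-module over $\widehat{\mathcal E}$ we define $\psi_\gamma$ in the same way.

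A $\varphi$-stable subspace is étale, by a dimension count, and so is $\psi$-stable. Likewise a $\Gamma$-stable subspace is stable under all $\psi_\gamma$. A choice of basis defines $v$ on $D$, and another choice changes it by a bounded amount.

**Lemma 2.2.** *Let $D$ be an étale $\varphi$-module over $\widehat{\mathcal E}$. There is $c\ge0$ such that, for all $z\ne0$ in $D$ and all $k\ge0$,*
$$\Big|\min_{a\in\mathcal O_K}v\big(\psi^k([a]z)\big)-p^{-k}v(z)\Big|\le c.$$

*Proof.* For $k=1$, write $z$ in the image under $\varphi$ of the chosen basis and apply (2.1). This gives a constant $c_1$. Since $\psi^k([a]\psi([b]z))=\psi^{k+1}([b+pa]z)$, induction gives the bound $c_1(1+p^{-1}+\cdots)\le2c_1$. ∎

## 3. Normalized length and approximate bases

In this section, we show that $\pi^{N_0}$ is approximately free over $\mathbb F_p[N/N_0]$. The main result is Theorem 3.6.

For $j\ge0$ put $R_j=\mathbb F_p[[N_{-j}]]=R^{1/p^j}$, and let $R_\infty=\bigcup_jR_j$. The valuation $v$ extends to $R_\infty$. For $k\in\mathbb Z$ let $\mathfrak a_k$ be the ideal generated by the $X_i^{p^k}$. Then
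$$x\in\mathfrak a_k\Rightarrow v(x)\ge p^k,\qquad x\notin\mathfrak a_k\Rightarrow v(x)<dp^{k+1}.\tag{3.1}$$
Put $\Lambda_j=R_j/\mathfrak a_0$ and $\Lambda=R_\infty/\mathfrak a_0$. The ring $\Lambda_j$ is the group algebra of a group of order $p^{dj}$, so it is self-injective.

A smooth representation $V$ of $N$ is an $R_\infty$-module. For a finite-dimensional subspace $W\subseteq V$, the sequence $p^{-dj}\dim R_jW$ is nonincreasing. Let $h(W)$ be its limit, and put
$$\ell(V)=\sup_Wh(W).$$
This is the normalized length of [Fal02, §2]. We call $V$ *null* if $\ell(V)=0$.

If $W$ generates $V$, then $\ell(V)=h(W)$. In particular $\ell(R_\infty\otimes_{R_j}Z)=p^{-dj}\dim Z$ for $Z$ of finite length, and $\ell(\Lambda)=1$.

**Lemma 3.1.**

1. *The function $\ell$ is additive in short exact sequences.*
2. *For $0\ne q\in R_j$, the kernel and cokernel of $q$ on $\Lambda_j$ have dimension at most $v(q)p^{dj}$. Hence $\ell(\Lambda/q\Lambda)\le v(q)$.*
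3. *If $i\geq 0$ and $\ell(R_\infty x)<p^{-di}$, then $x$ is killed by some $q\in R_\infty$ with $v(q)<dp^{1-i}$.*

*Proof.* (1) Let $0\to V'\to V\to V''\to0$ be exact. Taking $W$ to contain a given subspace of $V'$ and a lift of a given subspace of $V''$ shows that $\ell(V)\ge\ell(V')+\ell(V'')$.

Conversely, let $W\subseteq V$ have image $W''$. Put $W_j=R_jW$ and $U_j=W_j\cap V'$. For $i\ge j$, the kernel of $R_i\otimes_{R_j}U_j\to V$ lies in that of $R_i\otimes_{R_j}W_j\to V$. Therefore
$$\dim R_iU_j\ge\dim W_i-p^{d(i-j)}\dim R_jW''.$$
Divide by $p^{di}$, and let first $i$ and then $j$ tend to infinity. We get $\ell(V')\ge h(W)-h(W'')$.

(2) Order the monomials by $v$ and then lexicographically. Let $X^\alpha$ be the smallest monomial of $q$. The cokernel is spanned by the monomials of $\Lambda_j$ not divisible by $X^\alpha$. Their proportion is at most $\sum\alpha_i\le v(q)$. The kernel has the same dimension.

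(3) Since $\ell(R_\infty/\mathfrak a_{-i})=p^{-di}$, the annihilator of $x$ is not contained in $\mathfrak a_{-i}$. Now use (3.1). ∎

For a smooth representation $\pi$ of $S$, define
$$r(\pi)=\ell(\pi^{N_0}).$$
We have $txt^{-1}=x^p$ for $x\in R_\infty$. Hence $h(tW)=p^dh(W)$, and
$$\ell(\pi^{N_k})=p^{dk}r(\pi)\qquad(k\in\mathbb Z).\tag{3.2}$$

**Proposition 3.2.** *For a smooth representation $\pi$ of $G$,*
$$r(\pi)\le\liminf_mp^{-dm}\dim\pi^{K_m}.$$
*In particular, $r(\pi)$ is finite for $\pi\in\mathcal H_\zeta$.*

*Proof.* Let $W\subseteq\pi^{N_0}$ be finite-dimensional and fixed by $K_{m_0}$. For $m\ge m_0$, the space $t^mW$ is fixed by the upper unipotent, diagonal and lower unipotent parts of $K_m$. Thus $Rt^mW\subseteq\pi^{K_m}$. Since $Rt^mW=t^mR_mW$, the inequality follows. For $\pi\in\mathcal H_\zeta$ we have $\dim\pi^{K_m}=O(p^{dm})$ by [EP20, Prop. 2.18]. ∎

Until the end of §4, $\pi$ is a smooth representation of $S$ with $r=r(\pi)<\infty$.

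**Lemma 3.3.** *For every $R_j$-module $Z$ of finite length,*
$$\ell(\operatorname{Hom}_{R_j}(Z,\pi))=rp^{-dj}\dim Z.$$
*Consequently, for $Z'\subseteq Z$, the restriction map $\operatorname{Hom}_{R_j}(Z,\pi)\to\operatorname{Hom}_{R_j}(Z',\pi)$ has null cokernel.*

*Proof.* By (3.2), equality holds for $Z=\mathbb F_p$ and for $Z=R_j/\mathfrak a_k$. The first case gives the inequality $\le$ for all $Z$, by dévissage.

Choose an exact sequence $0\to Z_2\to Z_1\to Z\to0$ with $Z_1$ free over some $R_j/\mathfrak a_k$. By left exactness, equality for $Z_1$ and the inequalities for $Z_2$ and $Z$ force equality for $Z$. The last assertion follows from additivity. ∎

**Corollary 3.4.**

1. *For a subrepresentation $\pi'\subseteq\pi$, we have $r(\pi)=r(\pi')+r(\pi/\pi')$.*
2. *Let $V=\pi^{N_0}$, let $J\subseteq\Lambda_j$ be an ideal, and let $J^\perp$ be its annihilator. Then $V[J]/J^\perp V$ is null, where $V[J]$ is the submodule killed by $J$.*

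*Proof.* (1) Left exactness of invariants gives the inequality $\le$. For the converse, put $r'=r(\pi')$. Let $V_k$ consist of those $x\in\pi^{N_k}$ whose image in $\pi/\pi'$ is fixed by $N_0$. The map
$$V_k\to\operatorname{Hom}_R(\mathfrak a_0/\mathfrak a_k,\pi'),\qquad x\mapsto(a\mapsto ax),$$
has kernel $\pi^{N_0}$. Hence $\ell(V_k)\le r+r'(p^{dk}-1)$. Since $V_k\cap\pi'=\pi'^{N_k}$, the image of $V_k$ in $\pi/\pi'$ has length at most $r-r'$. These images exhaust $(\pi/\pi')^{N_0}$.

(2) We have $J^{\perp\perp}=J$, so generators of $J^\perp$ define an injection $\Lambda_j/J\to\Lambda_j^s$. The restriction map $V^s\to V[J]$ has image $J^\perp V$. Apply Lemma 3.3. ∎

**Definition 3.5.** Let $\delta>0$. A family $w_1,\dots,w_s\in\pi^{N_0}$ is *$\delta$-free* if, for every $j$, the kernel of the associated map $\Lambda_j^s\to\pi$ is killed by some $q\in R_j$ with $v(q)\le\delta$. It is a *$\delta$-basis* if, in addition, for each $x\in\pi^{N_0}$ there is $q\in R_\infty$ with $v(q)\le\delta$ and $qx\in\sum\Lambda w_i$.

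**Theorem 3.6.** *The number $r$ is an integer. For every $\delta>0$ there is a $\delta$-basis with $r$ elements.*

*Proof.* Put $V=\pi^{N_0}$.

**Claim.** If $s\geq0$ is an integer with $s-1<r$, then $\delta$-free families of $s$ elements exist for every $\delta>0$.

We use induction on $s$, the case $s=0$ being empty. Choose $i\geq0$ with $dp^{1-i}\le\delta/2$, and put $\mathfrak b=\mathfrak a_{-i}$. A composition series of $\Lambda_i$ filters $V$ by $p^{di}$ quotients of $V/\mathfrak bV$. Hence
$$\ell(V/\mathfrak bV)\ge rp^{-di}>(s-1)p^{-di}.$$
Choose $y_1,\dots,y_n\in V$ and $\kappa>0$ such that the $y_m$ generate a submodule of $V/\mathfrak bV$ of length at least $(s-1)p^{-di}+n\kappa$.

Next choose a $\delta'$-free family $w_1,\dots,w_{s-1}$ with $\delta'<\min(\kappa,\delta/2)$, and let $Y=\sum\Lambda w_l$. The image of $Y$ in $V/\mathfrak bV$ has length at most $(s-1)p^{-di}$. So for some $y=y_m$, the image $\bar y\in V/(Y+\mathfrak bV)$ satisfies
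$$\ell(\Lambda\bar y)\ge\kappa.\tag{3.3}$$

We show that $w_1,\dots,w_{s-1},y$ is $\delta$-free. Fix $j$. Let $q\in R_j$, with $v(q)\le\delta'$, kill the $\Lambda_j$-relations among the $w_l$. Put
$$J=\Big\{a\in\Lambda_j: ay\in\sum\Lambda_jw_l\Big\}.$$
For $a\in J$ write $ay=\sum c_l(a)w_l$. The map $a\mapsto(qc_l(a))_l$ is well defined and $\Lambda_j$-linear. By self-injectivity it is multiplication by some $(b_l)\in\Lambda_j^{s-1}$. Thus
$$qy-\sum b_lw_l\in V[J].$$

Suppose that $J^\perp\subseteq\mathfrak b\Lambda$. By Corollary 3.4(2), the module $\Lambda q\bar y$ is then null. By Lemma 3.1(2) we get $\ell(\Lambda\bar y)\le v(q)<\kappa$, contradicting (3.3).

So $J$ is killed by some $q'\in R_j$ outside $\mathfrak b$, and $v(q')<\delta/2$ by (3.1). In any $\Lambda_j$-relation among $w_1,\dots,w_{s-1},y$, the coefficient of $y$ lies in $J$. Hence $qq'$ kills all these relations. This proves the claim.

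By Lemma 3.1(2), a $\delta$-free family of $s$ elements generates a submodule of length at least $s(1-\delta)$. Taking $s=\lceil r\rceil$ and letting $\delta\to0$ gives $r=s$.

The quotient of $V$ by a $\delta'$-free family of $r$ elements therefore has length at most $r\delta'$. By Lemma 3.1(3), this family is a $\delta$-basis once $\delta'$ is small enough. ∎

## 4. Construction of the functor $D$

In this section, we attach to $\pi$ an étale $\varphi$-module of dimension $r$ over $\mathcal E$. The main result is Theorem 4.4.

Let $M=\pi^\vee$, and write $\psi$ for the action of $t^{-1}$ on $M$. A *$\psi$-map* is a continuous $R$-linear map from $M$ to an étale $\varphi$-module over $\widehat{\mathcal E}$ that commutes with $\psi$. For a finite set $W\subseteq\pi$, let $M_k(W)$ be the annihilator of $Rt^kW$ in $M$.

**Lemma 4.1.** *Let $\lambda$ be a $\psi$-map. There are a finite set $W\subseteq\pi^{N_0}$ and $\eta>0$ such that $v(\lambda(m))\ge\eta p^k$ for all large $k$ and all $m\in M_k(W)$.*

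*Proof.* Let $c$ be as in Lemma 2.2. By continuity, there is a finite set $W'\subseteq\pi$ such that $v(\lambda(m))\ge c+1$ whenever $m$ vanishes on $W'$.

If $m\in M_k(W')$, then every $\psi^k([a]m)$ with $a\in\mathcal O_K$ vanishes on $W'$. So $v(\lambda(m))\ge p^k$ by Lemma 2.2. Choose $j\geq0$ with $W'\subseteq\pi^{N_j}$, and take $W=t^{-j}W'$ and $\eta=p^{-j}$. ∎

For $u\in\pi^{N_0}$ and $k\ge0$, define
$$f_{k,u}:M\to R/\mathfrak a_k,\qquad f_{k,u}(m)=\sum_{a\in\mathcal O_K/p^k}m([a]t^ku)\,[a].$$
This map is continuous and $R$-linear, with kernel $M_k(\{u\})$. Put $u^+=\sum_{b\in\mathcal O_K/p}[b]tu$, which lies in $\pi^{N_0}$. The definition gives
$$f_{k,xu}=(x^*)^{p^k}f_{k,u}\qquad(x\in R_k),\tag{4.1}$$
$$f_{k,u^+}\equiv f_{k+1,u}\pmod{\mathfrak a_k},\tag{4.2}$$
$$f_{k+1,u}(m)=\sum_{b\in\mathcal O_K/p}[b]\,f_{k,u}(\psi([-b]m))^p.\tag{4.3}$$

Fix a $\delta$-basis $w=(w_1,\dots,w_r)$. Put $\theta=r(r+p)\delta$, and assume that $10r\theta\le1$. When $r=0$, all matrices below are empty and have determinant $1$.

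Let $f_k=(f_{k,w_i})_i:M\to(R/\mathfrak a_k)^r$. For the pairing in which the group elements are orthonormal, $f_k$ is the transpose of $(x_i)\mapsto\sum x_it^kw_i$. Its image is therefore the orthogonal complement of the module of relations. Since $w$ is $\delta$-free,
$$f_k(M)\supseteq q_k(R/\mathfrak a_k)^r\quad\text{for some }q_k\in R\text{ with }v(q_k)\le\delta p^k.\tag{4.4}$$
In the estimates below, $f_k(m)$ stands for an arbitrary lift to $R^r$.

**Proposition 4.2.** *There are an étale $\varphi$-module structure on $\widehat{\mathcal E}^r$, a $\psi$-map $\iota_w:M\to\widehat{\mathcal E}^r$ whose image spans, and matrices $T_k\in\mathrm{GL}_r(\operatorname{Frac}R)$ for large $k$, such that*
$$v(T_k^{\pm1})\ge-\theta p^k,\qquad v\big(\iota_w(m)-T_k^{-1}f_k(m)\big)\ge(1-3\theta)p^k\quad(m\in M).\tag{4.5}$$

*Proof.* We may assume $r\ge1$. Some element of $R_\infty$ of valuation at most $r\delta$ sends all the $w_i^+$ into $\sum\Lambda w_l$. By (4.1) and (4.2), there are therefore $k_0$, $q\in R_{k_0}$ and $C\in\mathrm M_r(R_{k_0})$ with $v(q)\le r\delta$ and
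$$q^{p^k}f_{k+1}\equiv\varphi^k(C)f_k\pmod{\mathfrak a_k}\qquad(k\ge k_0).\tag{4.6}$$

By (4.4), choose $m_1,\dots,m_r$ such that the matrix with columns $f_{k+1}(m_i)$ is $q_{k+1}$ times the identity. Evaluate (4.6) on them and take determinants. The left side has valuation at most $\theta p^k<p^k$. Hence $v(\det C)\le\theta$.

So $U=q^{-1}C$ is invertible, $v(U^{\pm1})\ge-\theta$, and
$$v\big(f_{k+1}(m)-\varphi^k(U)f_k(m)\big)\ge(1-\theta)p^k.$$
Put $T_k=\varphi^{k-1}(U)\cdots\varphi^{k_0}(U)$. Then $v(T_k^{\pm1})\ge-\theta p^k$, and
$$v\big(T_{k+1}^{-1}f_{k+1}(m)-T_k^{-1}f_k(m)\big)\ge(1-3\theta)p^k.$$
Thus $T_k^{-1}f_k$ converges uniformly to a map $\iota_w$ satisfying (4.5). The limit is independent of the lifts, continuous and $R$-linear.

By (4.4) and (4.5), there are $r$ elements of $T_k\iota_w(M)$ whose matrix differs from $q_k\cdot\mathrm{Id}$ by a matrix of valuation at least $(1-4\theta)p^k$. This exceeds $v(q_k)$, so the image of $\iota_w$ spans.

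Finally, $T_{k+1}=\varphi(T_k)U_0$ with $U_0=\varphi^{k_0}(U)$. Passing to the limit in (4.3) gives
$$\iota_w(m)=\sum_b[b]\,U_0^{-1}\varphi\big(\iota_w(\psi([-b]m))\big).$$
So $\iota_w$ is a $\psi$-map for the Frobenius $U_0^{-1}\varphi$ on $\widehat{\mathcal E}^r$. ∎

**Lemma 4.3.** *Choose $e_1,\dots,e_r\in M$ whose images under $\iota_w$ form a basis.*

1. *Let $m\in M$, and write $\iota_w(m)=\sum x_i\iota_w(e_i)$. For all large $k$ there are $\Delta,a_i\in R$ with*
$$v(\Delta)\le2r\theta p^k,\qquad v(\Delta x_i-a_i)\ge p^k/2.$$
2. *Let $\lambda,W,\eta$ be as in Lemma 4.1. If $2r\theta+|W|\delta<\eta$, then $\lambda=\alpha\circ\iota_w$ for a linear map $\alpha$.*

*Proof.* Let $F_k\in\mathrm M_r(R)$ have columns $f_k(e_i)$, and put $\Delta=\det F_k$. The matrices $T_k^{-1}F_k$ converge to an invertible matrix. So $v(\Delta)\le2r\theta p^k\le p^k/5$ for large $k$.

By Cramer's rule there are $a_i\in R$ such that
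$$m'=\Delta m-\sum a_ie_i\in\ker f_k.$$
By (4.5) we have $v(\iota_w(m'))\ge(1-3\theta)p^k$. This proves (1), and it shows that $a_i/\Delta\to x_i$ as $k\to\infty$.

For (2), choose $q\in R_\infty$ with $v(q)\le|W|\delta$ and $qW\subseteq\sum\Lambda w_i$. By (4.1), we have $(q^*)^{p^k}m'\in M_k(W)$ for large $k$. Hence
$$v\Big(\lambda(m)-\sum\frac{a_i}\Delta\lambda(e_i)\Big)\ge(\eta-|W|\delta-2r\theta)p^k.$$
In the limit, $\lambda(m)=\sum x_i\lambda(e_i)$. ∎

**Theorem 4.4.**

1. *There is a $\psi$-map $\iota:M\to\widehat D(\pi)$ through which every $\psi$-map factors by a unique morphism of $\varphi$-modules. Its image spans, and $\dim\widehat D(\pi)=r$.*
2. *The $\mathcal E$-span $D(\pi)$ of $\iota(M)$ is an étale $\varphi$-module of dimension $r$ over $\mathcal E$.*
3. *The assignment $\pi\mapsto D(\pi)$ is an exact contravariant functor on the smooth representations of $S$ with finite $r$.*

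*Proof.* (1) Fix one approximate basis $w^0$ as above, and put $\iota=\iota_{w^0}$. Let $w$ be a $\delta$-basis with $\delta$ small enough. Lemma 4.3(2) gives $\iota=\alpha\circ\iota_w$. The map $\alpha$ is surjective between spaces of dimension $r$, hence bijective. Applying Lemma 4.3(2) again, with $\delta$ as small as needed, we see that every $\psi$-map factors through $\iota$ by a unique linear map.

This linear map commutes with $\psi$, because the elements $x^p\iota(m)$ generate $\widehat D(\pi)$ additively. It then commutes with $\varphi$, because an element $y$ is determined by the $\psi([-b]y)$.

(2) Fix $e_1,\dots,e_r$ whose images under $\iota$ form a basis. By the above, they also give a basis under $\iota_w$ for all small $\delta$, with the same coordinates $x_i$. In Lemma 4.3(1) we may thus take $\theta$ arbitrarily small. Given a large $n$, choose $k$ with $2n\le p^k<2pn$. Then $v(\Delta)\le4pr\theta n$ and $v(\Delta x_i-a_i)\ge n$. Hence $x_i\in\mathcal E$, and $\dim_{\mathcal E}D(\pi)=r$.

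The identity $\iota(m)=\sum_b[b]\varphi(\iota(\psi([-b]m)))$ shows that $D(\pi)$ lies in the $\mathcal E$-span of $\varphi(D(\pi))$. That span has dimension at most $r$, so the two spaces are equal.

(3) Functoriality follows from (1). Let $0\to\pi'\to\pi\to\pi''\to0$ be exact, and let $Q$ be the cokernel of $\widehat D(\pi'')\to\widehat D(\pi)$. It surjects onto $\widehat D(\pi')$. The map $M\to Q$ factors through $\pi'^\vee$, so $\widehat D(\pi')$ also surjects onto $Q$. Hence $Q\cong\widehat D(\pi')$.

Corollary 3.4(1) now gives exactness of $\widehat D$. Exactness of $D$ follows, since $\widehat D=\widehat{\mathcal E}\otimes_{\mathcal E}D$. ∎

**Proposition 4.5.** *Suppose that $\pi$ is a smooth representation of $N\rtimes K^\times$. Then $D(\pi)$ is naturally an étale $(\varphi,\Gamma)$-module, and $\psi_\gamma\circ\iota=\iota\circ\gamma^{-1}$ for all $\gamma\in\Gamma$.*

*Proof.* Write $\widehat D=\widehat D(\pi)$. Define a continuous $R$-linear map from $M$ to $\gamma^*\widehat D=\widehat{\mathcal E}\otimes_{\gamma,\widehat{\mathcal E}}\widehat D$ by
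$$\lambda_\gamma(m)=\sum_{b\in\mathcal O_K/\gamma}[b]\otimes\iota(\gamma^{-1}[-b]m).$$
Both $\lambda_\gamma(m)$ and $\sum_{b\in\mathcal O_K/p}[b]\varphi(\lambda_\gamma(\psi([-b]m)))$ are equal to
$$\sum_{a\in\mathcal O_K/p\gamma}[a]\otimes\varphi\big(\iota((p\gamma)^{-1}[-a]m)\big).$$
So $\lambda_\gamma$ is a $\psi$-map. It induces $\beta_\gamma:\widehat D\to\gamma^*\widehat D$, which sends $D(\pi)$ into $\gamma^*D(\pi)$.

The same regrouping of sums gives $\beta_{\gamma\gamma'}=\gamma^*(\beta_{\gamma'})\circ\beta_\gamma$. The map $\beta_{p^n}$ is inverse to the linearization of $\varphi^n$. Hence every $\beta_\gamma$ is injective, and so bijective.

Put $\gamma(z)=\beta_\gamma^{-1}(1\otimes z)$. This defines the action, and the formula for $\psi_\gamma$ follows from that for $\lambda_\gamma$. For a unit $\gamma$ we have $\gamma(\iota(m))=\iota(\gamma m)$, so the action is continuous. ∎

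By Proposition 3.2, this constructs the exact functor of Theorem 1.1.

**Remark 4.6.** The rank of $D(\pi)$ over $\mathcal E_{\mathbb F}$ is $r(\pi)/[\mathbb F:\mathbb F_p]$. So $D(\pi)=0$ exactly when $\pi^{N_0}$ is null. This holds if $\pi$ is finite-dimensional, or if $N$ acts trivially. A principal series contains $C_c^\infty(K,\mathbb F)$ with codimension one, so it has rank one.

## 5. On the subobjects of $D(\pi)$

In this section, we prove Theorems 1.1 and 1.2. The key point is Proposition 5.1, where the definition of $\mathcal E$ is used.

We keep the notation of §4. Let $L\subseteq\widehat D(\pi)$ be a closed $R$-submodule with $\psi(L)\subseteq L$, and put
$$M^L=\bigcap_{k\ge0}\psi^k(\iota^{-1}(L)).$$
The terms of this intersection are closed and decreasing, and the $k$-th term is stable under $N_{-k}$. Since $\psi$ is bijective on $M$, the space $M^L$ is the largest $S$-stable subspace of $\iota^{-1}(L)$.

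Suppose that $\pi$ is an $\mathbb F$-linear representation of $N\rtimes K^\times$, and that $L$ is stable under $\mathbb F$ and all $\psi_\gamma$. Then $M^L$ is stable under $\mathbb F$ and $N\rtimes K^\times$, by Proposition 4.5.

**Proposition 5.1.** *If $L\cap D(\pi)\ne0$, then $\iota(M^L)\ne0$.*

*Proof.* Define $v$ on $\widehat D(\pi)$ by a basis $\iota(e_1),\dots,\iota(e_r)$, and let $c$ be as in Lemma 2.2. Take $0\ne z\in L\cap D(\pi)$ and an integer $n>2c+2$.

The coordinates of $z$ lie in $\mathcal E$. So for large $k$ there are $q\in R$ and $m'\in\sum Re_i$ with
$$v(qz)\le2p^k,\qquad v(qz-\iota(m'))\ge np^k.$$
By Lemma 2.2, there is $a\in\mathcal O_K$ such that $z'=\psi^k([a]qz)$ has valuation at most $c+2$. Note that $z'\in L$. By the same lemma, $m=\psi^k([a]m')$ satisfies $v(z'-\iota(m))\ge n-c$.

Hence the set of $m\in M$ with
$$v(\iota(m))\le c+2,\qquad\iota(m)\in L+\{y:v(y)\ge n-c\}$$
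is nonempty. These sets are closed and decrease with $n$. Since $M$ is compact and $L$ is closed, there is $m\in\iota^{-1}(L)$ with $v(\iota(m))\le c+2$.

Apply Lemma 2.2 to $\iota(m)$. For each $k$, it shows that $\psi^k(\iota^{-1}(L))$ contains an element whose image under $\iota$ has valuation at most $2c+2$. By compactness again, so does $M^L$. ∎

**Corollary 5.2.** *Let $D'\subseteq D(\pi)$ be a $\varphi$-stable subspace, and put $L=\widehat{\mathcal E}\otimes_{\mathcal E}D'$. Let $\pi'\subseteq\pi$ be the annihilator of $M^L$. Then $D'=D(\pi/\pi')$.*

*Proof.* The space $D''=D(\pi/\pi')$ is spanned by $\iota(M^L)$, so it lies in $L\cap D(\pi)=D'$. Suppose that $D''\ne D'$. Apply Proposition 5.1 to $\pi'$ and to the completion of $D'/D''\subseteq D(\pi')$. We get a nonzero $S$-stable subspace of $\pi'^\vee=M/M^L$. Its preimage in $M$ is contained in $\iota^{-1}(L)$, contradicting the maximality of $M^L$. ∎

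To pass from $B$ to $G$, we adapt an argument of Paškūnas ([Pas07]). Write $\sigma(N)$ for the span of the vectors $([a]-1)x$ with $a\in K$ and $x\in\sigma$.

**Lemma 5.3.** *Let $\pi$ be an admissible representation of $G$ over $\mathbb F$, and let $\pi'$ be a $B$-stable subspace. There is a $G$-subrepresentation $\pi_1$ with $\pi_1(N)\subseteq\pi'\subseteq\pi_1$.*

*Proof.* We first show that, if $\pi'\ne0$, then some nonzero $G$-subrepresentation $\sigma$ satisfies $\sigma(N)\subseteq\pi'$.

Take $0\ne y\in\pi'$. For large $j$, the vector $t^jy$ is fixed by the lower unipotent part of $I_1$. By the Iwahori decomposition, its $I_1$-span lies in $\pi'$. So $\pi'$ contains a nonzero $I_1$-fixed vector $x$. Let $\sigma$ be the $G$-span of $x$.

Put $s=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. Since $G=BI_1\sqcup BsI_1$, the $B$-representation $(\sigma+\pi')/\pi'$ is generated by the image $u$ of $sx$.

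Let $\tau=\operatorname{diag}(\varpi,1)$ and $\tau'=s\tau s$. The operator $U_\varpi=\sum_{a\in\mathcal O_K/\varpi}[a]\tau$ preserves the finite-dimensional space $\pi^{I_1}$. So $P(U_\varpi)x=0$ for some nonzero polynomial $P$.

For $a\in\mathcal O_K\setminus\varpi^k\mathcal O_K$ we have
$$s[a]\tau^k=\begin{pmatrix}-\varpi^k/a&1\\0&a\end{pmatrix}\begin{pmatrix}1&0\\\varpi^k/a&1\end{pmatrix}\in BI_1.$$
Hence $sU_\varpi^kx\equiv\tau'^ksx\pmod{\pi'}$, and so $P(\tau')u=0$.

The vectors $\tau'^ku$, for $k\in\mathbb Z$, therefore span a finite-dimensional space. It is fixed by an open subgroup of $N$ and by all $\tau'$-conjugates of that subgroup, hence by $N$. Since $N$ is normal in $B$, we get $\sigma(N)\subseteq\pi'$.

Now let $\pi_1$ be the sum of all $G$-subrepresentations $\sigma$ with $\sigma(N)\subseteq\pi'$. Suppose that $\pi'\not\subseteq\pi_1$. Applying the above to the admissible representation $\pi/\pi_1$, we find $\sigma\supsetneq\pi_1$ with $\sigma(N)\subseteq\pi'+\pi_1$. Then $([a]-1)^2=0$ on $(\sigma+\pi')/\pi'$, so $[pa]$ acts trivially there for every $a\in K$. Thus $\sigma(N)\subseteq\pi'$, a contradiction. ∎

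*Proof of Theorem 1.1.* (1) By Corollary 5.2, a subobject has the form $D(\pi/\pi')$, where $\pi'$ is stable under $\mathbb F$ and $N\rtimes K^\times$. Since $\pi$ has a central character, $\pi'$ is $B$-stable. Take $\pi_1$ as in Lemma 5.3. The group $N$ acts trivially on $\pi_1/\pi'$, so $D(\pi_1/\pi')=0$ and $D(\pi/\pi')=D(\pi/\pi_1)$.

(2) Faithfulness on the quotient category follows from exactness. Let $\alpha:D(\pi)\to D(\pi')$ be a morphism. Apply (1) to the kernel of the surjection
$$(\alpha,\mathrm{id}):D(\pi\oplus\pi')\to D(\pi').$$
This identifies the surjection with $D(\pi\oplus\pi')\to D(\sigma)$ for a subrepresentation $\sigma\subseteq\pi\oplus\pi'$. The projections $\sigma\to\pi$ and $\sigma\to\pi'$ induce $\alpha$ and the identity respectively. So $D$ kills the kernel and cokernel of $\sigma\to\pi'$, and $\alpha$ comes from the diagram $\pi'\leftarrow\sigma\to\pi$.

That kernel embeds in $\pi$, and that cokernel is a quotient of $\pi'$. Under the extra hypotheses both vanish, and $\alpha$ comes from a $G$-map. Such a map is unique, because the image of a map killed by $D$ is a subrepresentation of $\pi$ killed by $D$.

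(3) This follows from (1) and (2).

(4) Let $\sigma$ be an extension of $\pi'$ by $\pi$ with central character $\zeta$. It lies in $\mathcal H_\zeta$. By (2), a retraction of $D(\pi')\to D(\sigma)$ comes from a section $\pi'\to\sigma$. ∎

*Proof of Theorem 1.2.* By [Pas07, Thm. 1.1], $\pi$ is irreducible under $B$, hence under $N\rtimes K^\times$.

The compact module $\iota(M)$ is one of the submodules in the statement. If $L$ is any of them, then $M^L\ne0$ by Proposition 5.1, so $M^L=M$. Thus $D(\pi)^\natural=\iota(M)$ is the smallest.

Consider the map
$$M\to\varprojlim\nolimits_\psi D(\pi)^\natural,\qquad m\mapsto(\iota(t^km))_{k\ge0}.$$
Its kernel is $M^{\{0\}}$, which is stable and proper, hence zero. Given $(z_k)$ in the target, the closed sets $\{m:\iota(t^km)=z_k\}$ are nonempty and decreasing. So the map is surjective.

It is equivariant for the usual action on the target. There $\gamma^{-1}$ acts by $\psi_\gamma$, and $[a]$ acts on the $k$-th term by $[p^ka]$ for large $k$. ∎

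## 6. Comparison with $D_A(\pi)$

In this section, we relate $D$ to $D_A$ and prove Theorem 1.3. We assume that $K$ is unramified, that $p\ge5$, and that $\mathbb F$ contains the residue field of $K$.

Let $Z_1$ be the center of $I_1$, and let $\mathfrak n$ be the maximal ideal of $\mathbb F[[I_1/Z_1]]$. We recall two facts from [BHHMS1, §5.3].

- Choose $\mathbb Z_p$-bases of the upper unipotent, diagonal and lower unipotent parts of $I_1/Z_1$. Let $X_i,H_i,X_i^-$ be the corresponding elements $g-1$. Then $\mathfrak n^n$ is topologically spanned by the ordered monomials $X^aH^b(X^-)^c$ with $|a|+2|b|+|c|\ge n$.
- The graded ring for the $\mathfrak n$-adic filtration has a quotient $\overline R=\mathbb F[y_i,z_i]_{1\le i\le d}/(y_iz_i)$, where $\mathbb F[y_1,\dots,y_d]=\operatorname{gr}\mathbb F[[N_0]]$.

Put $y=y_1\cdots y_d$. The ring $A$ of [BHHMS2, §3.1] is obtained from $\mathbb F[[N_0]]$ by inverting a lift of $y$ and completing for $v$. So $A\subseteq\widehat{\mathcal E}_{\mathbb F}$.

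The module $D_A(\pi)$ is the completion of $A\otimes_{\mathbb F[[N_0]]}M$, where $M=\pi^\vee$ has the $\mathfrak n$-adic filtration. Its graded module is $(\operatorname{gr}M)[1/y]$. If $\operatorname{gr}M$ is an $\overline R$-module, then $D_A(\pi)$ is finite free over $A$ (see [Wan24, §1]). It is called étale if the map $m\mapsto\sum_b[b]\otimes\psi([-b]m)$ induces an isomorphism $D_A(\pi)\to\varphi^*D_A(\pi)$. The inverse then defines $\varphi$.

**Theorem 6.1.** *Let $\pi\in\mathcal H_\zeta$. Suppose that $\operatorname{gr}M$ is an $\overline R$-module and that $D_A(\pi)$ is étale. Then there is a natural isomorphism of $(\varphi,\Gamma)$-modules*
$$\widehat D(\pi)\cong\widehat{\mathcal E}_{\mathbb F}\otimes_AD_A(\pi).$$

*Proof.* The canonical map from $M$ to the right side is a $\psi$-map whose image spans. Theorem 4.4 gives an equivariant surjection from the left side to the right side. It remains to bound the rank of $\widehat D(\pi)$.

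**Claim.** For every $\varepsilon>0$, we have $v(\iota(\mathfrak n^nM))\ge(1-\varepsilon)n$ for large $n$.

Take a $\delta$-basis $w$ with $\delta$ small, so that $\iota$ and $\iota_w$ differ by a linear isomorphism. For large $k$, the vector $t^kw_i$ is fixed by $N_k$, by the lower unipotent part of $I_1$, and by an open diagonal subgroup independent of $k$.

Put $s_k=d(p^k-1)$. By the first fact above, $\mathfrak n^{s_k+c_0}$ kills $t^kw_i$, for some $c_0\ge1$ independent of $k$.

Let $p^{k-1}<n\le p^k$ and $m\in\mathfrak n^nM$, with $n$ large. Write $\mathfrak m$ for the maximal ideal of $R$. Then $m$ vanishes on $\mathfrak m^{s_k+c_0-n}t^kw_i$. In $R/\mathfrak a_k$, the orthogonal complement of $\mathfrak m^j$ is $\mathfrak m^{s_k+1-j}$. So $f_k(m)$ has a lift of valuation at least $n-c_0$. By (4.5),
$$v(\iota_w(m))\ge(1-3p\theta)n-c_0.$$
Since $\theta$ can be taken arbitrarily small, the claim follows.

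The module $y\operatorname{gr}M$ is killed by the $z_i$, so it is finitely generated over $\mathbb F[y_1,\dots,y_d]$. Choose $e_1,\dots,e_s\in M$ whose symbols form a maximal linearly independent family in it. Their images in $D_A(\pi)$ are $A$-linearly independent, so $s\le\operatorname{rank}_AD_A(\pi)$.

Some nonzero homogeneous polynomial in the $y_i$, of degree $n_0$ say, sends $\operatorname{gr}M$ into the span of these symbols. Lift it to $q\in\mathbb F[[N_0]]$, and put $L=\sum\mathbb F[[N_0]]e_i$. Then $q\,\mathfrak n^nM\subseteq L+\mathfrak n^{n+n_0+1}M$ for all $n$. Hence
$$q^jM\subseteq L+\mathfrak n^{j(n_0+1)}M.$$

Apply $\iota$, divide by $q^j$, and use the claim with $\varepsilon<1/(n_0+1)$. The error term tends to zero as $j\to\infty$. So $\iota(M)$ lies in the $\widehat{\mathcal E}_{\mathbb F}$-span of the $\iota(e_i)$. Thus $\widehat D(\pi)$ has rank at most $s$, and the surjection is an isomorphism. ∎

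*Proof of Theorem 1.3.* The module $\operatorname{gr}\pi^\vee$ is an $\overline R$-module, and $\pi$ has Gelfand–Kirillov dimension $d$ (see [BHHMS4, §1.2]). By [BHHMS3] and [Wan24, Thm. 1.1], $D_A(\pi)$ is étale of rank $2^d$. Theorem 6.1 gives the first assertion.

The hypotheses of Theorem 6.1 pass to every subrepresentation $\pi_1$. Indeed, $\operatorname{gr}\pi_1^\vee$ and $D_A(\pi_1)$ are quotients of $\operatorname{gr}\pi^\vee$ and $D_A(\pi)$. The map $D_A(\pi_1)\to\varphi^*D_A(\pi_1)$ is therefore a surjection of free modules of the same rank. So $D(\pi_1)$ and $D_A(\pi_1)$ have the same rank.

We check that this rank is strictly increasing in $\pi_1$. Let $\bar\rho$ be the local Galois representation.

- Suppose that $\bar\rho$ is semisimple. By [BHHMS4, §1.1], $\pi_1$ is generated by its $\mathrm{GL}_2(\mathcal O_K)$-socle, and the length of this socle is the dimension of Breuil's module $D_\xi^\vee(\pi_1)$. That dimension equals $\operatorname{rank}_AD_A(\pi_1)$ by [BHHMS2, §3.1.3].
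- Suppose that $\bar\rho$ is not semisimple. By [BHHMS4, §1.1], $\pi_1$ is generated by $\pi_1^{K_1}$. By [Wan24, Lemma 9.1], this space is determined by the set of its constituents that are Serre weights of $\bar\rho^{\mathrm{ss}}$. By [Wan24, Thm. 1.2], that set has $\operatorname{rank}_AD_A(\pi_1)$ elements.

By exactness, $D$ kills no nonzero subquotient of $\pi$. Full faithfulness now follows from Theorem 1.1(2), and the map on subrepresentations is surjective by Theorem 1.1(1).

Finally, suppose that $D(\pi/\pi_1)=D(\pi/\pi_2)$ inside $D(\pi)$. By exactness both equal $D(\pi/(\pi_1+\pi_2))$. So $D$ kills $(\pi_1+\pi_2)/\pi_i$ for $i=1,2$, and $\pi_1=\pi_2$. ∎
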